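# Estimating the global treatment effect from a Bernoulli experiment under contagion

Claude

*Autonomous unpublished manuscript*

**Abstract.** When people respond to each other's behavior, a treatment can reach every unit of a network and no exposure model holds. We show that the global average treatment effect can nevertheless be estimated at a polynomial rate from one Bernoulli experiment and one measurement of the outcomes. The network is any known graph of bounded degree. Each unit may follow its own unknown, nonlinear, time-varying rule with hidden states and independent shocks. The only restriction on the rules is that the social multiplier is bounded, by a constant of any size. Assuming only that spillovers decay geometrically with distance cannot give more than a logarithmic rate. Our estimator is explicit and linear in the outcomes. For maximum degree $d$, the best exponent of $n$ is $\exp(-\Theta(\log^2 d))$. For heterogeneous probit and logit rules, and for subcritical cascades, a second estimator attains error $n^{-\Theta(1/\log d)}$, and no experimental design improves on this beyond the constant in the exponent.

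## 1 Introduction

A decision to launch a treatment usually rests on the *global average treatment effect* (GATE), which compares a population in which everyone is treated with the same population when no one is. The evidence is usually a Bernoulli experiment, or A/B test, in which neither state occurs. If units interfere with each other, some assumption is needed to connect the two (Basse and Airoldi 2018).

The usual assumption is an exposure model, under which an outcome depends only on treatments in a known neighborhood (Manski 2013; Aronow and Samii 2017). This setting now has a developed theory of design (Ugander et al. 2013; Kandiros et al. 2024) and of minimax risk (Kandiros, Harshaw and Sävje 2026). For Bernoulli designs, Cortez-Rodriguez, Eichhorn and Yu (2023) give unbiased estimators when interactions within a neighborhood have low order. Peng, Ye and Zheng (2025) reduce bias with a Taylor expansion.

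**The difficulties of contagion for global effects.** Eckles, Karrer and Ugander (2017) point out that the main reason to expect interference also invalidates exposure models. If people react to their neighbors' behavior, effects travel arbitrarily far. Chin (2018) takes this problem as his starting point and asks for an agnostic way to correct an experiment that has already been run. He proposes regression on features of the treatment vector and analyzes it under a correctly specified linear model.

Later work has changed the estimand, the design or the assumptions. Leung (2022a) shows that spillovers decay geometrically in standard models of social interaction, and estimates exposure contrasts under the given design. Menzel (2025) also studies effects local to the experiment. Leung (2022b) and Faridani and Niehaus (2022) estimate the GATE in spatial populations using growing clusters. The latter paper also treats unit-level randomization when outcomes are linear in the treatments. Other methods fit a Markov random field (Tchetgen Tchetgen, Fulcher and Shpitser 2021; Bhattacharya and Sen 2024), or use repeated measurements and random interference matrices (Shirani and Bayati 2024). We know of no published polynomial rate for the original problem, with a Bernoulli design, a general network, and unknown nonlinear responses that differ across units.

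There is good reason to doubt that such a rate exists. On a well-connected network, the largest fully treated ball in a Bernoulli experiment has radius $O(\log\log n)$. Spillovers from beyond that radius leave a bias that shrinks only as a power of $1/\log n$.

**Towards an agnostic approach to contagion.** Our contributions are (a) an estimator that attains a polynomial rate under every local contagion process with a bounded social multiplier, and (b) upper and lower bounds showing how the exponent depends on the degree and on the design. The table gives the worst-case root mean squared errors for networks of maximum degree $d$.

| Assumption | Bernoulli design | Best design |
|---|---|---|
| Geometric decay only | at least $(\log n)^{-C}$ | not studied here |
| Arbitrary rules, bounded multiplier | $n^{-\exp(-\Theta(\log^2 d))}$ | $n^{-\Theta(1/\log d)}$ |
| Subcritical probit, logit or cascade | $n^{-\Theta(1/\log d)}$ | $n^{-\Theta(1/\log d)}$ |

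The reason for the improvement is that contagion must travel along edges. Several treatments can interact in an outcome only if all of their effects arrive. We prove that such interactions are exponentially small in the size of the smallest *tree* joining the treatments to the outcome. Trees with $c\log n$ edges therefore suffice for polynomial accuracy, and a Bernoulli experiment does treat sets of that size.

The methods owe much to statistical physics and approximate counting. Influence matrices go back to Dobrushin (1968), and the link between mixing and analyticity to Dobrushin and Shlosman (1987). For Gibbs measures, first-order coupling conditions are known to give deterministic counting algorithms (Chen et al. 2024) and zero-freeness (Shao and Shi 2026). Our Proposition 2 is a dynamic result in the same spirit. Regrouping a sum into intervals of subsets, as in Section 3, is an idea of Penrose (1967). Section 4 adapts the interpolation method of Barvinok (2016) and Patel and Regts (2017).

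Section 2 sets out the model. Section 3 gives the estimator and the main theorem. Section 4 treats networks of large degree, and Section 5 concludes. The appendix contains the proofs.

## 2 Setup and contagion models

There are $n$ units on a known undirected graph $G$ with maximum degree at most $d$, where $d\ge3$. Write $B_i(r)$ for the set of units within distance $r$ of $i$, so that $|B_i(r)|\le(d+1)^r$.

**Assumption 1.** The treatments $W_1,\dots,W_n$ are independent Bernoulli$(\pi)$ variables with $\pi\in(0,1)$, and are independent of the potential outcomes.

Put $q=\min(\pi,1-\pi)$. Our upper bounds hold, with the same proofs, for known unit-specific probabilities in $[q,1-q]$.

The potential outcomes $Y_i(w)\in[0,1]$, for $w\in\{0,1\}^n$, may be random. We observe $W$ and $Y_i=Y_i(W)$. Define
$$\mu_i(w)=\mathbf E\,Y_i(w),\qquad \bar\mu(w)=\frac1n\sum_{i=1}^n\mu_i(w),\qquad \tau=\bar\mu(\mathbf 1)-\bar\mu(\mathbf 0).$$
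The *error* of an estimator means its root mean squared error.

### 2.1 A general model of contagion

**Model 1 (Local contagion).** Each unit has a state in a standard Borel space. The initial states $X_{i,0}$ are fixed. For $t=1,\dots,T$,
$$X_{i,t}=\phi_{i,t}\big(w_{B_i(1)},\,X_{B_i(1),\,t-1},\,\varepsilon_{i,t}\big),$$
where the shocks $\varepsilon_{i,t}$ are independent. The outcome is $Y_i(w)=y_i(X_{i,T})\in[0,1]$.

The analyst does not observe the states. The measurable maps $\phi_{i,t}$ and $y_i$, the laws of the shocks, and the horizon $T$ are all unknown. No two units need share a rule. Fixed traits are absorbed into the rules, so they may be related to the network in any way. Arbitrary neighborhood interference is the case $T=1$.

### 2.2 The social multiplier

For $s\le t$, start two copies of the process at time $s$ from configurations that differ only at unit $j$. Give them the same treatments and shocks. Let $D^{t,s}_{ij}$ be the supremum, over treatments and such pairs of configurations, of the probability that the copies differ at unit $i$ at time $t$.

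**Assumption 2 (Bounded multiplier).** For all $i$ and all $t\le T$,
$$\sum_{s=0}^{t}\sum_{j=1}^n D^{t,s}_{ij}\le K.$$

The left side is the total influence on one unit of all current and past states. The assumption concerns changes to one state at a time and says nothing directly about interactions.

If every row of $D^{t,t-1}$ sums to at most $\rho<1$, then Assumption 2 holds with $K=1/(1-\rho)$, by (7) below. In the binary version of the linear-in-means model (Manski 1993) with peer coefficient $\beta\in(0,1)$, this is the familiar multiplier $1/(1-\beta)$. In the probit model of Eckles et al. (2017), with peer coefficient $\beta$, one may take $\rho=0.4|\beta|$.

One-step contraction is not required, however. Some units may follow deterministic majority rules, and disturbances may grow for a while before fading. On a lattice, Assumption 2 holds for every monotone binary process whose all-zero and all-one copies agree at each site exponentially fast, uniformly in the treatments and the starting time.

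### 2.3 Model assumptions and decay of spillovers

It is natural to discard the mechanism and retain only the decay it implies. The following simple observation shows that this loses too much.

**Proposition 1.** *Let Assumption 1 hold and let $\rho\in(0,1)$. Consider all potential outcomes such that $|Y_i(w)-Y_i(w')|\le\rho^s$ whenever $w$ and $w'$ agree on $B_i(s)$. If every ball of radius $r$ has at least $\log(2n)/\log(1/\pi)$ units, then every estimator of $\tau$ has worst-case error at least $\rho^r/3$.*

On an expander one may take $r=O(\log\log n)$, so the error is at least $(\log n)^{-C}$.

## 3 Interference features and the general estimator

### 3.1 Feature construction

Fix a target assignment $a\in\{0,1\}^n$, and define the features
$$H_j=\frac{\mathbb 1\{W_j=a_j\}}{\mathbf P(W_j=a_j)},\qquad \chi_S=\prod_{j\in S}(H_j-1).$$
The Horvitz–Thompson weight for a ball of radius $M$ is
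$$\prod_{j\in B_i(M)}H_j=\sum_{U\subseteq B_i(M)}\chi_U. \tag{1}$$
Its variance is exponential in the volume of the ball. We want to keep only terms that lie on small trees. Truncating (1) directly need not give a convergent approximation, because nearby treatments can interact strongly. We therefore group those terms first.

For sets of units $I$ and $S$, let $\ell_I(S)$ be the least number of edges needed to join every member of $S$ to some member of $I$. Write $\ell_i$ for $\ell_{\{i\}}$. Thus $\ell_i(S)\le M$ means that $S\cup\{i\}$ lies in a connected set of at most $M+1$ units.

Fix a radius $R$. Call $S\subseteq B_i(M)\setminus\{i\}$ *separated* if all distances between distinct members of $S\cup\{i\}$ exceed $R$. Let $A_i(S)$ consist of the units $k\in B_i(M)\setminus S$ that lie within distance $R$ of $i$, or within distance $R$ of some $j\in S$ with $j<k$. Define
$$\psi_i=\sum_{\substack{S\text{ separated}\\ \ell_i(S)\le M}}\chi_S\prod_{k\in A_i(S)}H_k, \tag{2}$$
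$$\hat\mu(a)=\frac1n\sum_{i=1}^n\psi_iY_i,\qquad \hat\tau=\hat\mu(\mathbf 1)-\hat\mu(\mathbf 0). \tag{3}$$

The term $S=\emptyset$ is the usual weight for an exposure model of radius $R$. The terms with $|S|=1$ are linear corrections for more distant treatments, like the regressors of Chin (2018). The remaining terms correct for interactions. We hold $R$ fixed and let $M$ grow as $\log n$.

### 3.2 Bounds on interactions

Let $f$ be a function of several coordinates and let $S$ be a nonempty set of them. Choose two values for each coordinate in $S$ and one value for each other coordinate. The alternating sum of $f$ over the resulting $2^{|S|}$ corners is a *mixed difference*. Let $\delta_S(f)$ be the supremum of its absolute value.

For $0<z\le1/2$ and $u>1$, put
$$\|f\|_I=\sum_{S\ne\emptyset}\delta_S(f)\,z^{|S|}\,u^{\ell_I(S)},$$
with the convention $0\cdot\infty=0$. Write $\mu_{ij}(w)=\mathbf E[Y_i(w)Y_j(w)]$.

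**Assumption 3 (Summable interactions).** For some $z$, $u$ and $\Gamma\ge1$:

(a) $n^{-1}\sum_i\|\mu_i\|_{\{i\}}\le\Gamma$ and $n^{-2}\sum_{i\ne j}\|\mu_{ij}\|_{\{i,j\}}\le\Gamma$.

(b) $\operatorname{Cov}(Y_i(w),Y_j(w))\le\Gamma u^{-M}$ for all $w$, all integers $M\ge0$, and all $i,j$ at distance greater than $2M$.

This looks much stronger than Assumption 2, since it controls interactions of every order. The central step of the paper is that it follows from it.

**Proposition 2.** *Model 1 and Assumption 2 imply Assumption 3. With $L=\lceil2K^2\rceil$ and $\Lambda=2(d+1)^{4L}$, one may take*
$$u=(5/4)^{1/(4L)},\qquad z=\Lambda^{-5}/1000,\qquad \Gamma=8.$$

The next result converts summability into a finite-sample bound.

**Proposition 3.** *Let Assumptions 1 and 3 hold. Suppose each weight $\psi_i$ depends only on the treatments in $B_i(M)$ and satisfies $\mathbf E\psi_i^2\le V$. Suppose also that every function $f$ of those treatments satisfies*
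$$\big|\mathbf E[\psi_if(W)]-f(a)\big|\le\eta\sum_{S\ne\emptyset}\delta_S(f)\,z^{|S|}u^{\ell_i(S)/4}. \tag{4}$$
*Then*
$$\mathbf E\big(\hat\mu(a)-\bar\mu(a)\big)^2\le4\Gamma\big(\eta+\eta^2+z^{-1}u^{-M}\big)+\frac{(V+1)(d+1)^{2M}}{n}. \tag{5}$$

### 3.3 Rates of convergence

For the weights (2), $\eta$ decays geometrically in $M$, while $V$ grows only geometrically in $M$. This gives the first half of our main result.

**Theorem 1.** *Fix $K>1$ and let Assumption 1 hold. There are positive constants $c_1,c_2,d_0$, depending only on $K$ and $\pi$, such that the following hold for the processes satisfying Model 1 and Assumption 2.*

*(a) There are choices of $R$ and $M$, depending only on $(n,d,K,\pi)$, for which the estimator (2)–(3) satisfies*
$$\sqrt{\mathbf E(\hat\tau-\tau)^2}\le Cn^{-\alpha},\qquad \alpha=\exp(-c_1\log^2d),$$
*for every network and every such process. Here $C$ depends only on $(d,K,\pi)$. The same bound holds for $\hat\mu(a)-\bar\mu(a)$ at each fixed $a$.*

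*(b) For $d\ge d_0$ and all sufficiently large $n$, there is a network on which every estimator of $\tau$ has worst-case error at least $n^{-\alpha'}$, where $\alpha'=\exp(-c_2\log^2d)$.*

The bound in (a) does not depend on $T$ or on the state space. It therefore covers processes run arbitrarily close to equilibrium. Each weight has at most $2\sqrt n$ terms, so the estimator can be computed in polynomial time.

Part (b) shows that the unusual dependence on $d$ belongs to the problem. Its proof uses only binary states and monotone threshold rules that do not change over time.

### 3.4 Inference

The constants in Theorem 1(a) can be read from (5). By Markov's inequality for the squared error, $\hat\tau\pm Cn^{-\alpha}/\sqrt p$ covers $\tau$ with probability at least $1-p$ at every sample size. This interval uses a bound on the multiplier. Point estimation does not require one.

**Corollary 1.** *Fix $d$ and $\pi$. There is one estimator, not depending on $K$, that is within $O_p(n^{-\alpha_K})$ of $\tau$ for every finite $K$, where $\alpha_K>0$.*

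### 3.5 Relationship with other designs

A design is any distribution for $W$, drawn independently of the shocks.

**Proposition 4.** *Consider Model 1 under Assumption 2, with $K>1$.*

*(a) Let $G$ be connected, with average distance $\bar r=n^{-2}\sum_{i,j}\operatorname{dist}(i,j)$. Every design and estimator has worst-case error at least $\frac12(1-1/K)^{\bar r}$.*

*(b) On every network, some design and estimator has error at most $Cn^{-c/\log d}$, where $c,C>0$ depend only on $K$.*

Some bound on the multiplier is thus necessary: if $K\ge\bar r+1$, no design has worst-case error below $1/(2e)$. For fixed $K$, the two parts match up to the constant in the exponent on networks with $\bar r=O(\log n/\log d)$. Comparison with Theorem 1(b) shows that design matters greatly for threshold rules of large degree. For several standard models it matters much less, as we show next.

## 4 Adjustments for networks of large degree

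**Model 2 (Index rules).** This is Model 1 with binary states, uniform shocks on $[0,1]$, and
$$X_{i,t}=\mathbb 1\Big\{\varepsilon_{i,t}\le h_{i,t}\Big(\sum_{j\in B_i(1)}(\gamma_{ijt}w_j+\beta_{ijt}X_{j,t-1})\Big)\Big\}.$$
On the interval spanned by its possible arguments, $h_{i,t}$ takes values in $[0,1]$ and satisfies $|h_{i,t}^{(m)}|\le m!$ for all $m\ge1$. Moreover,
$$\sum_j(|\gamma_{ijt}|+|\beta_{ijt}|)\le\kappa,\qquad \sup|h_{i,t}'|\sum_j|\beta_{ijt}|\le\rho,$$
where $0<\rho<1$.

Probit, logit and linear links, with unit-specific intercepts, are allowed. The links and coefficients are unknown.

Irreversible adoption can violate Assumption 2, because a changed state may persist forever. The next model allows for it.

**Model 3 (Cascades).** The potential outcomes are fixed. Each $Y_i(w)$ is an arbitrary function of the treatments in an unknown connected set $C_i\ni i$. For some $\nu>0$,
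$$\frac1n\sum_ie^{\nu|C_i|}\le\Gamma.$$

For example, consider an independent cascade in which treatment changes a unit's seeding, susceptibility and infectiousness. Suppose each edge $j\to i$ is capable of transmitting, under some assignment, independently with probability $p_{ij}$, and that $\sum_jp_{ij}\le\rho<1$. Let $C_i$ be the set of units that reach $i$ through such edges.

Take $\nu=\rho-1-\log\rho$. Since $e^\nu\prod_j\{1+p_{ij}(1/\rho-1)\}\le1/\rho$, induction on the generations of a dominating branching process gives $\mathbf Ee^{\nu|C_i|}\le1/\rho$. Conditionally on the potential outcomes, Model 3 therefore holds with a $\Gamma$ whose mean is at most $1/\rho$.

In both models, Assumption 3 holds with constants free of $d$. To exploit this, we replace grouping by tapering. Let $Z_1,Z_2,\dots$ be independent with
$$\mathbf P(Z_l=m)=\frac{z}{2m}\big(1-e^{-2/z}\big)^m,\qquad m\ge1.$$
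Put $J=\lfloor M\log u/(8\log(1/z))\rfloor$ and $t_k=\mathbf P(Z_1+\dots+Z_k\le J)$. The new weights are
$$\psi_i=\sum_{S:\ \ell_i(S)\le M}t_{|S|}\,\chi_S. \tag{6}$$
These are tapered versions of the weights of Cortez-Rodriguez et al. (2023), with trees in place of neighborhoods.

**Theorem 2.** *Let $3\le d\le n$, and suppose Model 2 or Model 3 holds. In Model 2 put $\Gamma=4$. There are constants $c,C>0$, depending only on $(\pi,\rho,\kappa)$ or on $(\pi,\nu)$, such that the following hold.*

*(a) Under Assumption 1, the estimator (3) with weights (6) and suitable $z,u,M$ has error at most $C\sqrt\Gamma\,n^{-c/\log d}$ on every network. The tuning does not depend on $\Gamma$.*

*(b) Suppose $\kappa\ge1$ in Model 2, or $\Gamma\ge2e^\nu$ in Model 3. On some network, every design and estimator has worst-case error at least $\frac14n^{-C/\log d}$.*

In these models, uniformly consistent estimation over networks of degree at most $d$ is therefore possible exactly when $\log d=o(\log n)$. Whenever some design achieves it, a Bernoulli design does.

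## 5 Discussion

Contagion invalidates exposure models, but it imposes a structure of its own. If the social multiplier is bounded, interactions are concentrated on small trees. That is enough to extrapolate at a polynomial rate from an ordinary A/B test to any fixed assignment, without fitting a response model.

The results have clear limits. The upper and lower bounds match only up to constants inside the exponents. Our constants are far too conservative to guide tuning at realistic sample sizes, and Theorem 1(b) shows that part of this slowness is unavoidable for unrestricted rules. We prove no central limit theorem, and we require the network to be known. Exact exponents, and practical data-driven choices of $R$ and $M$, remain open.

## A Proofs for Section 2

We use the standard two-point bound. Suppose two models have effects that differ by $\Delta$ and can be coupled to give the same data with probability at least $1/2$. On that event, the two squared errors of any estimator sum to at least $\Delta^2/2$. One of the mean squared errors is therefore at least $\Delta^2/8$, and the worst-case error is at least $\Delta/3$.

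### A.1 Proof of Proposition 1

Compare $Y_i\equiv0$ with $Y_i(w)=\rho^r\prod_{j\in B_i(r)}w_j$. Both satisfy the decay condition, and their effects differ by $\rho^r$. The data agree unless some ball of radius $r$ is fully treated. By a union bound, this has probability at most $1/2$. ∎

## B Proofs for Section 3

### B.1 Proof of Proposition 2

Extend the process to times $t\le0$ by letting $\phi_{i,t}$ be the constant $X_{i,0}$. The outcomes are unchanged, and $D^{t,s}=0$ when $s<0$ and $s<t$.

*Step 1: contraction over $L$ periods.* Let $s\le r\le t$. Condition on the two copies at time $r$, and pass from one to the other by changing one unit at a time. The later shocks are independent of the earlier ones, so a union bound gives, entrywise,
$$D^{t,s}\le D^{t,r}D^{r,s}. \tag{7}$$
We now use an argument familiar from Datko (1972). For $s\ge0$, (7) and Assumption 2 give $\sum_jD^{t,s}_{ij}\le K\sum_kD^{t,r}_{ik}$. Summing over $r=s,\dots,t$ yields
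$$(t-s+1)\sum_jD^{t,s}_{ij}\le K^2.$$
Hence every row of $D^{t,t-L}$ sums to at most $1/2$, for every $t\le T$.

*Step 2: covariances.* Put $r=\lfloor M/L\rfloor$. Let $\tilde Y_i(w)$ be the outcome when the process is restarted from its initial configuration at time $T-rL$, with the same shocks. By Step 1, $\mathbf P(\tilde Y_i(w)\ne Y_i(w))\le2^{-r}$.

The variable $\tilde Y_i(w)$ depends only on shocks in $B_i(M)$. For units more than $2M$ apart the restarted outcomes are independent, so
$$\operatorname{Cov}(Y_i(w),Y_j(w))\le4\cdot2^{-r}\le8u^{-M}.$$
This is Assumption 3(b).

*Step 3: mixed differences across one block.* Consider bounded functions $f(w,x)$ of $2n$ coordinates, where $w_j$ and $x_j$ are both located at unit $j$. Distances and $\ell_I$ refer to these locations.

Fix a block of $L$ periods, with influence matrix $D$. Let $\Phi(w,x)$ be the random configuration at its end when it starts from $x$. The coordinate $\Phi_k$ depends only on treatments, states and shocks in $B_k(L)$. Put
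$$Qf(w,x)=\mathbf Ef(w,\Phi(w,x)).$$

Call a nonempty set of coordinates *linked* if it is connected under the relation of being within distance $4L$. Fix a member $j(C)$ of each linked set $C$, and define
$$g_k(C)=\begin{cases}D_{kj}&\text{if }C=\{x_j\},\\ 2^{|C|}\,\mathbb 1\{\operatorname{dist}(k,j(C))\le L\}&\text{otherwise.}\end{cases}$$
We claim that
$$\delta_S(Qf)\le\sum_{S_0}\ \sum_{k_1,\dots,k_m}\delta_{S_0\cup\{x_{k_1},\dots,x_{k_m}\}}(f)\prod_{l=1}^mg_{k_l}(C_l). \tag{8}$$
Here $S_0$ ranges over subsets of the treatment coordinates in $S$, and $C_1,\dots,C_m$ are the maximal linked subsets of $S\setminus S_0$. In each nonzero term the $k_l$ are distinct.

To prove (8), first separate the two roles of $w$ by writing $f(w',\Phi(w,x))$. A simultaneous change in $w'_j$ and $w_j$ is a change in the first followed by a change in the second. So a mixed difference over $S$ is a sum, over $S_0$, of mixed differences in which $S_0$ acts on $w'$ and $S\setminus S_0$ acts on the inputs of $\Phi$.

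Fix one such term, and fix the shocks. The outputs within distance $L$ of $C_l$ depend on the choice of corner only through its coordinates in $C_l$. These output regions are disjoint, and all other outputs are constant. Thus the term is the integral of a mixed difference of $f$ over $S_0$ against a product of signed measures, one for each region.

Pair the corners of $C_l$ that differ only in $j(C_l)$. This writes the $l$th measure as a signed sum of $2^{|C_l|-1}$ differences of point masses. Write each difference as a telescoping sum in which one output changes at a time. Let $N_l(k)$ count the pairs whose outputs differ at $k$. Expanding the product bounds the absolute value of the term by
$$\sum_{k_1,\dots,k_m}\delta_{S_0\cup\{x_{k_1},\dots,x_{k_m}\}}(f)\prod_lN_l(k_l).$$

The counts $N_l$ depend only on shocks within distance $2L$ of $C_l$, so they are independent across $l$. Also $\mathbf EN_l(k)\le g_k(C_l)$. Taking expectations proves (8).

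*Step 4: a norm that does not increase.* Put $b=\Lambda^{-4}/100$, so that $z=b/(10\Lambda)$. Give each treatment coordinate weight $z$ and each state coordinate weight $b$. Let $\omega(S)$ be the product of the weights in $S$, and define
$$\mathcal N(f)=\sum_{S\ne\emptyset}\delta_S(f)\,\omega(S)\,u^{\ell_I(S)}.$$
In a nonzero term of (8), all of $C_l$ can be joined to $k_l$ with at most $4L|C_l|$ edges. Hence
$$\ell_I(S)\le\ell_I(S_0\cup\{x_{k_1},\dots,x_{k_m}\})+4L\sum_l|C_l|.$$

Multiply (8) by $\omega(S)u^{\ell_I(S)}$ and sum over $S$. A term is determined by $S_0$, the set $E=\{x_{k_1},\dots,x_{k_m}\}$, and the linked set attached to each member of $E$. Dropping the restrictions among these linked sets gives
$$\mathcal N(Qf)\le\sum_{S_0\cup E\ne\emptyset}\delta_{S_0\cup E}(f)\,z^{|S_0|}u^{\ell_I(S_0\cup E)}\prod_{x_k\in E}\sigma_k, \tag{9}$$
where $\sigma_k=\sum_{C\text{ linked}}g_k(C)\,\omega(C)\,u^{4L|C|}$.

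At most $\Lambda$ coordinates lie within distance $4L$ of a unit. A linked set of size $m$ is the range of a tour of a spanning tree, with $2(m-1)$ steps. So at most $\Lambda^{2m}$ linked sets of size $m$ have $g_k(C)\ne0$.

Recall that $u^{4L}=5/4$. Treating single states, single treatments and larger sets in turn, we obtain
$$\sigma_k\le\frac54\cdot\frac b2+\frac54\Lambda z+\sum_{m\ge2}\Big(\frac52\Lambda^2b\Big)^m\le\frac{5b}8+\frac b8+\frac b8<b.$$
Therefore $\mathcal N(Qf)\le\mathcal N(f)$.

*Step 5: iteration.* For $|I|\in\{1,2\}$, take $f=\prod_{i\in I}y_i(x_i)$. Then $\mathcal N(f)\le2b+b^2\le1$. Apply Step 4 to successive blocks, backward from time $T$, until a negative time is reached. The resulting function is $\mu_i$ or $\mu_{ij}$. Its norm is at most $1$, which gives Assumption 3(a). ∎

### B.2 Proof of Proposition 3

Put $\eta'=\eta+\eta^2+z^{-1}u^{-M}$. For any function $f$, changing all treatments outside $\bigcup_{i\in I}B_i(M)$ changes $f$ by at most the sum of $\delta_{\{k\}}(f)$ over those units. This sum is at most $z^{-1}u^{-M}\|f\|_I$. Conditioning on the outside treatments and applying (4) gives
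$$|\mathbf E[\psi_iY_i]-\mu_i(a)|\le\eta'\|\mu_i\|_{\{i\}}. \tag{10}$$

Now suppose $\operatorname{dist}(i,j)>2M$. For $S\subseteq B_i(M)$ and $S'\subseteq B_j(M)$, we have
$$\ell_i(S)+\ell_j(S')\le4\,\ell_{\{i,j\}}(S\cup S'). \tag{11}$$
To see this, take an optimal edge set for the right side, of size $\ell$. If it joins all of $S$ to $i$, then $\ell_i(S)\le\ell$. Otherwise it joins some $k\in S$ to $j$, which forces $\ell>M$. Adding a shortest path from $i$ to $k$ then shows that $\ell_i(S)\le\ell+M\le2\ell$. The same argument applies to $S'$.

Let $e_i$ be the operator that sets the treatments in $B_i(M)$ to their values in $a$. Write integration against $\psi_i$ as $e_i+\mathcal E_i$. The two balls are disjoint, so integration against $\psi_i\psi_j$ is
$$e_ie_j+\mathcal E_ie_j+e_i\mathcal E_j+\mathcal E_i\mathcal E_j.$$
The operator $\mathcal E_j$ commutes with mixed differences in $B_i(M)$. Two applications of (4) give
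$$|\mathcal E_i\mathcal E_jf|\le\eta^2\sum_{S,S'\ne\emptyset}\delta_{S\cup S'}(f)\,z^{|S|+|S'|}u^{(\ell_i(S)+\ell_j(S'))/4}.$$
The two middle terms satisfy the corresponding bounds with factor $\eta$ and one set empty. Using (11), and changing the outside treatments as before, we obtain
$$|\mathbf E[\psi_i\psi_jY_iY_j]-\mu_{ij}(a)|\le\eta'\|\mu_{ij}\|_{\{i,j\}}.$$

At most $n(d+1)^{2M}$ ordered pairs remain, including those with $i=j$. For each, $\mathbf E[\psi_i\psi_jY_iY_j]\le V$ and $\mu_{ij}(a)\ge0$. Writing $\bar Y(a)=n^{-1}\sum_iY_i(a)$, we conclude that
$$\mathbf E\hat\mu(a)^2\le\mathbf E\bar Y(a)^2+\Gamma\eta'+V(d+1)^{2M}/n.$$
By (10), $\mathbf E\hat\mu(a)\ge\bar\mu(a)-\Gamma\eta'$. Since $0\le\bar\mu(a)\le1$, expanding the square gives
$$\mathbf E(\hat\mu(a)-\bar\mu(a))^2\le\operatorname{Var}\bar Y(a)+3\Gamma\eta'+V(d+1)^{2M}/n.$$
Finally, Assumption 3(b) gives
$$\operatorname{Var}\bar Y(a)\le\Gamma u^{-M}+(d+1)^{2M}/n. \tag{12}$$
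This proves (5). ∎

### B.3 Proof of Theorem 1(a)

We record two facts that are also used in Appendix C.

First, multiplying by $H_j$ inside an expectation sets $W_j$ to $a_j$. So multiplying by $\chi_S$ produces an average of mixed differences over $S$. For $S\ne\emptyset$ and nonnegative functions $v_j$ with $\mathbf Ev_j(W_j)=1$, this gives
$$\Big|\mathbf E\Big[f\,\chi_S\prod_{j\notin S}v_j(W_j)\Big]\Big|\le\delta_S(f). \tag{13}$$

Second, at most $(d+1)^{2M}$ connected sets contain $i$ and have at most $M+1$ units. Each is the range of a walk from $i$ of length $2M$ that is allowed to pause.

*Regrouping.* Given $U\subseteq B_i(M)$, scan its members in increasing order. Keep a member if it is more than $R$ away from $i$ and from all members already kept. The result is separated. By induction along the scan, it equals a given separated set $S$ exactly when $S\subseteq U\subseteq S\cup A_i(S)$. Summing (1) over these intervals yields
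$$\prod_{j\in B_i(M)}H_j=\sum_{S\text{ separated}}\chi_S\prod_{k\in A_i(S)}H_k.$$
By (13), every function $f$ of the treatments in $B_i(M)$ therefore satisfies
$$|\mathbf E[\psi_if]-f(a)|\le\sum_{S\text{ separated},\ \ell_i(S)>M}\delta_S(f).$$

*Accuracy.* Take $z$ and $u$ from Proposition 2, and set $R=\lceil16\log(1/z)/\log u\rceil$. Let $S$ be separated and nonempty. A tour of an optimal tree for $S$ has length $2\ell_i(S)$ and visits $|S|+1$ units that are more than $R$ apart. Hence $|S|\le2\ell_i(S)/R$, and
$$z^{|S|}u^{\ell_i(S)/4}\ge u^{\ell_i(S)/8}.$$
Thus (4) holds with $\eta=u^{-M/8}$.

*Size of the weights.* The sum (2) has at most $(d+1)^{2M}2^{M+1}$ terms. Each has at most $(M+1)(d+1)^R$ factors, and each factor has absolute value at most $1/q$. We may therefore choose $V\ge1$ with
$$V(d+1)^{2M}\le e^{\lambda(M+1)},\qquad \lambda=\log\big(4(d+1)^6\big)+2(d+1)^R\log(1/q).$$

Take $M=\lfloor\log n/(2\lambda)\rfloor$. By (5), the mean squared error is at most a constant times $n^{-\log u/(16\lambda)}+n^{-1/2}$. So the error of $\hat\mu(a)$ is at most $Cn^{-\log u/(32\lambda)}$.

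Here $u$ depends only on $K$, and $R=O(K^4\log d)$. It follows that $\log u/(32\lambda)\ge\exp(-c_1\log^2d)$ for some $c_1=c_1(K,\pi)$. The triangle inequality gives the bound for $\hat\tau$. ∎

### B.4 Proof of Theorem 1(b)

Put
$$\rho=1-\frac1K,\qquad k=d-1,\qquad r=\Big\lfloor\frac{\log k}{2\log(1/\rho)}\Big\rfloor,\qquad p_0=\frac{\rho(1-\pi)}2.$$
Throughout, $d$ is large in terms of $K$ and $\pi$. States are binary and start at zero. Activation with probability $p$ means that a uniform shock is at most $p$.

*A threshold tree.* Take a complete $k$-ary tree whose internal levels are numbered $0,\dots,r$ upward. Each leaf takes its own treatment as its state. A unit at level $s$ with $Z$ active children is active in the next period with probability $\rho(Z/k-\theta_s)_+$, where
$$\theta_0=\frac{1+\pi}2,\qquad \theta_s=\frac{p_0\rho^{s-1}}{2r}\quad(1\le s\le r).$$

Under global treatment, let $p_s$ be the probability that a level-$s$ unit is active at a time $t\ge s+2$. At level $0$ this is the $p_0$ above. At higher levels, $p_s\ge\rho(p_{s-1}-\theta_s)$. Induction gives $p_s\ge p_0\rho^s(1-s/(2r))$. Hence $p_r\ge p_0/(2\sqrt k)$, and $\rho p_r/2\ge1/k$ for large $d$.

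Under the Bernoulli design, we claim that a level-$s$ unit is active at any given time with probability at most $e^{-h_s}$, where
$$h_0=(1-\pi)^2k/2,\qquad h_s=h_{s-1}\,k\theta_s/2.$$
For $s=0$ this is Hoeffding's inequality. For large $d$ we have $h_0\ge2\log k$ and $k\theta_s/2\ge p_0\sqrt k/(4r)\ge k^{1/3}$, so every $h_s$ is at least $2\log k$.

Activation at level $s\ge1$ requires at least $\lceil k\theta_s\rceil$ active children. The children are independent, because their subtrees are disjoint. The probability is therefore at most $(ke^{-h_{s-1}})^{\lceil k\theta_s\rceil}\le e^{-h_s}$. This proves the claim, and $h_r\ge k^{r/3}$.

*A chain of trees.* Put $m=\lceil\log(2n)/h_r\rceil$. Take a path $v_1,\dots,v_m$, and join each $v_l$ to the root $o_l$ of its own threshold tree. Let $v_l$ activate with probability $(\rho/2)\,x_{o_l}x_{v_{l-1}}$, where $x_{v_0}=1$. Take $T=m+r+2$ and let outcomes equal final states.

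All degrees are at most $d$. Every row of $D^{t,t-1}$ sums to at most $\rho$, so Assumption 2 holds. The probability that $Y_{v_m}=1$ is:

- at least $k^{-m}$ under global treatment;
- zero under global control;
- at most $e^{-mh_r}\le1/(2n)$ under the design.

*The two models.* The chain has $mg$ units, where $g$ does not depend on $n$. Let $G$ consist of $\lfloor n/(mg)\rfloor$ copies, together with inactive isolated units. Compare this process with the one in which every $v_m$ is always inactive.

No unit responds to $v_m$, so the two data sets agree with probability at least $1/2$. For large $n$, the effects differ by at least
$$\frac{k^{-m}}{2mg}=n^{-(\log k)/h_r-o(1)}.$$
Since $h_r\ge k^{r/3}$, we have $(\log k)/h_r<\exp(-c_2\log^2d)$ for large $d$, with $c_2=1/(7\log(1/\rho))$. The two-point bound completes the proof. ∎

### B.5 Proof of Corollary 1

For each integer $k\ge2$, let $\hat\tau_k$ be the estimator tuned to multiplier $k$ and clipped to $[-1,1]$. Let $e_k$ be the smaller of $2$ and its error bound from Theorem 1(a). We may assume $e_k\ge n^{-1/2}$.

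Let $\mathcal I_k$ be the closed interval $\hat\tau_k\pm k\sqrt{e_k}$. For large $k$ it contains $[-1,1]$. Choose the least $\hat k$ for which $\bigcap_{k\ge\hat k}\mathcal I_k$ is nonempty, and report the midpoint of that intersection.

Round $K$ up to an integer that is at least $2$. With probability at least $1-\sum_{k\ge K}e_k/k^2$, all the intervals with $k\ge K$ contain $\tau$. This probability tends to one by dominated convergence. On that event $\hat k\le K$, so the estimate lies in $\mathcal I_K$ and is within $2K\sqrt{e_K}$ of $\tau$. ∎

### B.6 Proof of Proposition 4

(a) The construction resembles the focal-unit argument of Faridani and Niehaus (2022). Choose a unit $o$ whose average distance to all units is at most $\bar r$, and a breadth-first tree rooted there. Let $o$ have state $\theta_{w_o}$, where $\theta_0,\theta_1\in\{0,1\}$. Every other unit activates with probability $\rho=1-1/K$ times its parent's state. Assumption 2 holds, and for $T=n$,
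$$\tau=(\theta_1-\theta_0)\,\frac1n\sum_i\rho^{\operatorname{dist}(o,i)}.$$

Let $\theta_0$ and $\theta_1$ be independent fair bits. Under any design, $\theta_{1-W_o}$ remains a fair bit given the data and $\theta_{W_o}$. The worst-case error is therefore at least $\frac1{2n}\sum_i\rho^{\operatorname{dist}(o,i)}$. By Jensen's inequality, this is at least $\rho^{\bar r}/2$.

(b) We use a simplified form of the design of Kandiros et al. (2024). Put $M=\lfloor\log n/(12\log(d+1))\rfloor$. The claim is trivial if $M=0$.

Mark each unit independently with probability $p=(d+1)^{-2M}$, and give it a fair binary label. A marked unit with no other mark within distance $2M$ assigns its label to all of $B_i(M)$. These balls are disjoint. All remaining units receive control.

For $a\in\{\mathbf 0,\mathbf 1\}$, the event that $i$ assigns the label $a_i$ has probability at least $p/(2e)$. Let $\psi_i$ be its indicator divided by its probability. On this event, Step 1 of B.1 shows that $Y_i\ne Y_i(a)$ with conditional probability at most $2^{-\lfloor M/L\rfloor}$. Weights at distance greater than $4M$ are independent. Hence
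$$\mathbf E|\hat\mu(a)-\bar Y(a)|\le2^{-\lfloor M/L\rfloor}+\sqrt{2e(d+1)^{6M}/n}.$$
Combine this with (12). After clipping $\hat\mu(a)$ to $[0,1]$, the mean squared error is at most the mean absolute error, which gives the claim. ∎

## C Proofs for Section 4

### C.1 Proof of Theorem 2(a)

**Lemma 1.** *Models 2 and 3 satisfy Assumption 3, with $z$ and $u$ depending only on $(\rho,\kappa)$ or on $\nu$.*

*Proof.* For Model 2, use the notation of B.1 with blocks of one period, and put $u=\rho^{-1/2}$. The argument of Step 2 bounds the covariances by $4\rho^M\le4u^{-M}$.

Let $\tilde f$ be the multilinear extension of $f$ to $[0,1]^{2n}$. It satisfies $|\partial_U\tilde f|\le\delta_U(f)$. Let $p_k(w,x)$ be the activation probability of unit $k$, extended to this cube by its formula. Then $Qf(w,x)=\tilde f(w,p(w,x))$.

A mixed difference is the integral of the corresponding mixed derivative. Since $\tilde f$ is multilinear, the product rule assigns each coordinate of $S$ to one argument of $\tilde f$. Therefore
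$$\delta_S(Qf)\le\sum\delta_{S_0\cup E}(f)\prod_{x_k\in E}\sup|\partial_{S_k}p_k|.$$
The sum is over sets $S_0$ of treatment coordinates in $S$, sets $E$ of state coordinates, and partitions of $S\setminus S_0$ into nonempty blocks $S_k$ indexed by $E$.

In a nonzero term, $S_k$ is located in $B_k(1)$. Summing as in Step 4 gives (9), now with
$$\sigma_k=\sum_{C\ne\emptyset}\sup|\partial_Cp_k|\,\omega(C)\,u^{|C|}\le\rho ub+\kappa uz+\sum_{m\ge2}(\kappa ub)^m,$$
for any $z\le b$. Here we used that the sum, over sets of $m$ coordinates, of $m!$ times the product of their absolute coefficients is at most $\kappa^m$.

Since $\rho u<1$, we can choose $b\le1/3$ and then $z$, depending only on $(\rho,\kappa)$, so that $\sigma_k\le b$. Step 5 then applies unchanged.

For Model 3, the covariances vanish. Take $u=e^{\nu/4}$ and $z=\min(\nu/8,1/2)$. Let $|I|\le2$ and $s=\sum_{i\in I}|C_i|$. A mixed difference of $\prod_{i\in I}Y_i$ over $S$ vanishes unless $S\subseteq\bigcup_{i\in I}C_i$. In that case it is at most $2^{|S|}$ in absolute value, and $\ell_I(S)\le s$. The norm is thus at most $((1+2z)u)^s\le e^{\nu s/2}$. Average over $I$, using
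$$e^{\nu(|C_i|+|C_j|)/2}\le\tfrac12\big(e^{\nu|C_i|}+e^{\nu|C_j|}\big).\qquad∎$$

We now verify the hypotheses of Proposition 3 for the weights (6). Let $f$ be a function of the treatments in $B_i(M)$, and let $N_f$ denote the sum on the right of (4). Define the polynomial
$$F(\zeta)=\mathbf E\Big[f\prod_{j\in B_i(M)}\big(1+\zeta(H_j-1)\big)\Big]=\sum_{S\subseteq B_i(M)}\zeta^{|S|}\,\mathbf E[f\chi_S].$$
Then $F(1)=f(a)$.

*A complex neighborhood.* For $t\in[0,1]$, expand $F$ around $t$ and apply (13) with $v_j=1-t+tH_j$. This gives $|F'(t)|\le N_f/z$, and $|F(t+h)-F(t)|\le N_f$ for complex $|h|\le z$. Hence $|F-F(0)|\le2N_f/z$ within distance $z$ of $[0,1]$.

*Continuation.* Put
$$\varphi(\xi)=-\frac z2\log(1-\xi),\qquad \xi_1=1-e^{-2/z},\qquad \xi_2=1-\tfrac12e^{-2/z}.$$
Then $\varphi(0)=0$ and $\varphi(\xi_1)=1$. For $|\xi|\le\xi_2$, we have $|\operatorname{Im}\varphi|\le0.8z$ and $-0.35z\le\operatorname{Re}\varphi\le1+0.35z$. So $\varphi$ maps this disk into the neighborhood above.

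Let $\theta=\xi_1/\xi_2<1$. By Cauchy's estimate, the Taylor polynomial of $F\circ\varphi$ of degree $J$, evaluated at $\xi_1$, differs from $F(1)$ by at most
$$\frac{2N_f\,\theta^{J+1}}{z(1-\theta)}.$$
The map $s\mapsto\varphi(\xi_1s)$ is the probability generating function of $Z_1$. The value of that Taylor polynomial is therefore $\sum_{S\subseteq B_i(M)}t_{|S|}\mathbf E[f\chi_S]$.

*Truncation.* We have $0\le t_k\le1$, and $t_k=0$ for $k>J$. By (13), removing the sets with $\ell_i(S)>M$ changes the last sum by at most $z^{-J}u^{-M/4}N_f\le u^{-M/8}N_f$. Thus (4) holds with
$$\eta=\frac{2\theta^{J+1}}{z(1-\theta)}+u^{-M/8}\le C'e^{-c'M},$$
where $c',C'>0$ depend only on $z$ and $u$.

*Second moment.* The $\chi_S$ are orthogonal, with $\mathbf E\chi_S^2\le(1/q-1)^{|S|}$. Summing over the subsets of each connected set counted in B.3 gives
$$\mathbf E\psi_i^2\le V=(d+1)^{2M}q^{-M-1}.$$

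Take $M=\lfloor\log n/(2\log((d+1)^4/q))\rfloor$. The last term of (5) is then at most $2/(q\sqrt n)$. The first is at most a constant times $\Gamma n^{-2c/\log d}$, for some $c>0$ free of $d$. The triangle inequality gives the bound for $\hat\tau$. ∎

### C.2 Proof of Theorem 2(b)

Take a tree of maximum degree at most $d$ in which every unit is within distance
$$r=\Big\lceil\frac{\log n}{\log(d-1)}\Big\rceil\le\frac{3\log n}{\log d}$$
of a root $o$.

The process in B.6(a) satisfies Model 2 with linear links. It gives worst-case error at least $\rho^r/2$.

For Model 3, let the root and $\lfloor(n-1)e^{-\nu r}\rfloor$ other units have outcome $\theta_{w_o}$, with $C_i$ the path from $i$ to $o$. Let every other unit have outcome zero and $C_i=\{i\}$. Then $n^{-1}\sum_ie^{\nu|C_i|}\le2e^\nu$. The first group contains at least $ne^{-\nu r}/2$ units. The same prior on $(\theta_0,\theta_1)$ gives worst-case error at least $e^{-\nu r}/4$.

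Both bounds are at least $\frac14n^{-C/\log d}$ for a suitable $C$. ∎
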